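\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\ext}{{\textstyle\bigwedge^2}}
\newcommand{\tp}{{}^t}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Bez}{Bez}

\title{On the Holomorphy of Exterior-Square $L$-functions\\ Twisted by Modular Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\pi$ be a unitary cuspidal representation of $GL_n$ over a number field, and let $f$ be a holomorphic newform of weight at least two. We prove that the partial exterior-square $L$-function of $\pi$, twisted by $f$ and by a unitary idele class character, continues meromorphically to the complex plane. It has at most finitely many poles, all on the line $\Re(s)=1$. There is no restriction on $n$, on the field, on the ramification, or on the archimedean components of $\pi$.
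\end{abstract}

\section{Introduction}

Let $F$ be a number field and $\pi$ a unitary cuspidal representation of $GL_n(\A_F)$, $n\geq2$. Functoriality predicts that $\ext\pi$ is automorphic. Hence, for each unitary cuspidal representation $\tau$ of $GL_m$, the partial $L$-function $L^S(s,\ext\pi\times\tau)$ should be meromorphic, with poles only on $\Re(s)=1$. These twists are also what a converse theorem would require.

The case $m=1$ has been studied at length. Jacquet and Shalika \cite{JS} found an integral representation. Belt \cite{Be} showed that their local integrals can be made nonzero at any given point, and deduced that the only possible poles are at $s=0$ and $s=1$. The completed function was treated by Kim \cite{Ki} for odd $n$ and by Miller and Schmid \cite{MS} over $\Q$. Jo and Yadav \cite{JY} treat it over any number field, using the local theory of Jiang, Liu, Sun and Tian \cite{JLST}.

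For $m=2$ the Langlands--Shahidi method \cite{Sh} gives a meromorphic continuation when $n\leq7$, the last case coming from $E_8$. See \cite{CG} for recent work on $n=4$. For larger $n$ no reductive group has the required Levi subgroup, and we know of no integral representation.

Here we extend Belt's theorem to twists of rank two, for all $n$. Let $f$ be a newform over $\Q$ of weight at least two and any level, and $\chi$ a unitary idele class character of $F$. We prove that the Euler product $L^S(s,\ext\pi\times f\otimes\chi)$, of degree $n(n-1)$, is meromorphic on $\mathbb{C}$ and holomorphic outside a finite subset of $\Re(s)=1$. A pole forces an explicit relation among the Satake parameters at every place outside $S$. See Theorem \ref{global}. We do not assume that $f$ has a base change to $F$.

The Satake parameters of $f$ define two characters $\mu_1,\mu_2$ of the ideles. They are not automorphic, but their product is. We apply two Jacquet--Shalika integrals, twisted by $\mu_1$ and $\mu_2$, to the two variables of the Kuznetsov formula. Reversing the usual unfolding would require Poisson summation, which is not available for either integral alone. For the two together it can be replaced by Voronoi summation for $f$ over the algebras $F[t]/(q)$. Over totally real fields, that formula follows from Dieulefait's base change theorem \cite{Di}. We show that for rapidly oscillating test functions it then holds for every $q$, up to a negligible error. As in \cite{Be}, a local nonvanishing theorem at a prescribed point finally locates the poles.

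Several ideas are borrowed. The orbital integrals of Section 5 are those of Jacquet and Rallis \cite{JR}. Their study through partial Fourier transforms and the Weil representation is due to W.~Zhang \cite{Z1,Z2} and Beuzart-Plessis \cite{BP}. The Kuznetsov and Voronoi formulas were combined in low rank by Herman \cite{He} and by Blomer and Leung \cite{BL}. Our test vectors are Howe vectors and their archimedean analogues, as in Nelson \cite{Ne}, together with the oldforms of Reeder \cite{Re}.

We do not prove the whole of what is expected. We obtain no functional equation, we do not treat twists by Maass forms, and we do not exclude poles on $\Re(s)=1$ when $f$ has no complex multiplication.

Section 2 sets up the local integrals, for both parities of $n$. Section 3 proves the nonvanishing theorem. Section 4 constructs test functions at the archimedean and ramified places. Section 5 proves the summation formula, and Section 6 the global theorem.

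\section{Local Considerations}

\subsection{Statement of the Main Local Result}

In Sections 2--4, $F$ is a local field of characteristic zero, $\psi$ is a nontrivial additive character, and $\mu_1,\mu_2$ are quasicharacters of $F^\times$ with product $\omega$. In $GL_k$ we have the upper unipotent group $N_k$ with its usual character $\psi$, the mirabolic group $P_k$, and the long Weyl element $w_k$. We write $\epsilon=(0,\ldots,0,1)$.

Let $k=2a$ or $2a+1$. We write block matrices with respect to the basis $e_1,e_3,\ldots,e_{2a-1}$; $e_{2a+1}$; $e_2,e_4,\ldots,e_{2a}$, omitting the middle block when $k$ is even. Put $\underline h=\diag(h,1,h)$ for $h\in GL_a$, and
\[
x(Z)=\begin{pmatrix}1&0&Z\\&1&0\\&&1\end{pmatrix},\quad
y(b)=\begin{pmatrix}1&b&0\\&1&0\\&&1\end{pmatrix},\quad
r(\xi)=\begin{pmatrix}1&0&0\\&1&\xi\\&&1\end{pmatrix}.
\]
The last two occur only for odd $k$. Throughout, $b$ is a column and $\xi$ a row. We have
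\begin{equation}\label{heis}
y(b)r(\xi)=x(b\xi)r(\xi)y(b).
\end{equation}
For even $k$, the Jacquet--Shalika integral of a Whittaker function $W$ is
\[
J(W,\Phi,\mu)=\int_{N_a\backslash GL_a}\int W(x(Z)\underline h)\,\psi(-\Tr Z)\,\Phi(\epsilon h)\,\mu(\det h)\,dZ\,dh,
\]
with $Z$ taken modulo upper triangular matrices. For odd $k$ one omits $\Phi$ and replaces $\mu$ by $\mu|\cdot|^{-1}$. For unramified data, $J(W,\Phi,\mu|\cdot|^s)=L(s,\ext\pi\otimes\mu)$ \cite[Sections 7 and 9]{JS}.

For even $k$, let $H_k=H_k^\vee$ be the group of all $x(Z)\underline h$, and let
\[
X_k=\{(\xi,g,\xi')\},\qquad X_k^\vee=\{(b,g,b')\},
\]
where $g\in GL_k$ and the vectors have length $a$. For odd $k$, let $X_k=X_k^\vee=GL_k$. In that case $H_k$ is generated by the $x(Z)\underline h$ and the $y(b)$, and $H_k^\vee$ by the $x(Z)\underline h$ and the $r(\xi)$. A pair $(s,s')$ in $H_k\times H_k$, or in $H_k^\vee\times H_k^\vee$, acts on the right on $X_k$, or on $X_k^\vee$, by
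\[
g\mapsto s^{-1}g\,\tp s'^{-1},\qquad \xi\mapsto\xi h,\qquad b\mapsto h^{-1}b,
\]
and similarly on the primed vectors. Each space carries an invariant function. For odd $k$, let $d$ and $d^\vee$ be the $(k,k)$ entries of $g$ and $g^{-1}$. For even $k$, in terms of blocks,
\[
d=\xi\,g_{22}\,\tp\xi',\qquad d^\vee=\tp b'\,(g^{-1})_{11}\,b.
\]

For nonarchimedean $F$, define $\FF:C_c^\infty(X_k^\vee)\to C_c^\infty(X_k)$ as follows. For even $k$ it is the Fourier transform with kernel $\psi(\xi b+\xi'b')$. For odd $k$, choose a lattice of vectors $b$ such that $\phi$ is invariant under these $y(b)$ on both sides. Let $\mathfrak L$ be the dual lattice, and put
\[
\FF\phi(g)=\int_{\mathfrak L\times\mathfrak L}\phi\big(g\cdot(r(\xi),r(\xi'))\big)\,d\xi\,d\xi'.
\]
Every linear form that we apply to $\FF\phi$ is invariant under $y(b)$ and transforms under $x(Z)$ by $\psi(\Tr Z)$. By (\ref{heis}), such a form kills the translates with $\xi$ or $\xi'$ outside $\mathfrak L$. So enlarging $\mathfrak L$ has no effect.

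Let $\pi$ be an irreducible generic representation of $GL_n(F)$, with $F$ nonarchimedean. It has a nondegenerate bilinear form with $(\pi(g)u,u')=(u,\pi(\tp g)u')$. Thus $\pi(\Xi)$, for $\Xi\in C_c^\infty(GL_n)$, is a tensor $T(\Xi)\in\pi\otimes\pi$. For $\phi=\Phi\otimes\Xi\otimes\Phi'$ on $X_n$, put
\[
\mathcal B(s,\phi)=\big(J(\cdot,\Phi,\mu_1|\cdot|^s)\otimes J(\cdot,\Phi',\mu_2|\cdot|^s)\big)\,T(\Xi).
\]

\begin{thm}\label{main}
Let $F$ be nonarchimedean, with uniformizer $\varpi$ and residue cardinality $q_F$. Let $\pi,\psi,\mu_1,\mu_2$ be unramified, and let $\alpha_1,\ldots,\alpha_n$ be the Satake parameters of $\pi$. Fix $s_0\in\mathbb{C}$, and suppose that there is an $i$ such that
\[
\alpha_i\alpha_j\mu_l(\varpi)\neq q_F^{s_0-1}\qquad\text{for all }j\neq i\text{ and }l=1,2.
\]
Then there is $\phi^\vee\in C_c^\infty(X_n^\vee)$, on whose support $d^\vee$ is a unit and $|\det g|$ is constant, such that
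\[
\mathcal E(s)=\frac{\mathcal B(s,\FF\phi^\vee)}{L(s,\ext\pi\otimes\mu_1)\,L(s,\ext\pi\otimes\mu_2)}
\]
is a Laurent polynomial in $q_F^{-s}$ with $\mathcal E(s_0)\neq0$.
\end{thm}

\subsection{Preliminary Considerations}

The \emph{open cell} is the set of points with $g=u\,\diag(m_1,\delta,m_2)\,\tp u'$, where $u,u'$ are block upper unipotent. For even $k$ we have $u=x(Z)$, and there is no $\delta$. For odd $k$ we write $u=x(Z)y(b)r(\xi)$ on $X_k$ and $u=x(Z)r(\xi)y(b)$ on $X_k^\vee$, and likewise for $u'$.

For $\phi$ on $X_k$, let $\phi^\natural(m_1,\delta,m_2,\xi,\xi')$ be the integral of $\phi\cdot\psi(\Tr Z+\Tr Z')$ over the remaining coordinates. Define $\phi^\natural(m_1,\delta,m_2,b,b')$ on $X_k^\vee$ in the same way. Then
\begin{equation}\label{fourier}
(\FF\phi)^\natural(\cdot,\xi,\xi')=\iint\phi^\natural(\cdot,b,b')\,\psi\big((-1)^k(\xi b+\xi'b')\big)\,db\,db'.
\end{equation}
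This is clear for even $k$. For odd $k$, let $\mathfrak L$ grow to $F^a$ and apply (\ref{heis}).

Put $X=m_1m_2^{-1}$ and $X'=\tp m_1\tp m_2^{-1}$. With $j$ running from $0$ to $a-1$, set
\[
\Delta_1=\det(\xi X^j),\quad\Delta_2=\det(\xi'X'^j),\quad
\Delta_1^\vee=\det(X^jb),\quad\Delta_2^\vee=\det(X'^jb').
\]
A point of $X_k$ or $X_k^\vee$ is \emph{regular} if it lies in the open cell and its two determinants are nonzero. The group acts freely on regular points. The \emph{orbital integral} of $\phi$ is its integral over a regular orbit, for left Haar measure, against
\[
\mu_1(\Delta_1)\mu_2(\Delta_2)\psi(\Tr Z+\Tr Z')\quad\text{or}\quad
\mu_1^{-1}(\Delta_1^\vee)\mu_2^{-1}(\Delta_2^\vee)\psi(\Tr Z+\Tr Z').
\]

For nonarchimedean $F$, diagonal $\gamma$ and $\phi=\Phi\otimes\Xi\otimes\Phi'$, let $\KK(\phi,\gamma)$ be the result of applying $J(\cdot,\Phi,\mu_1)\otimes J(\cdot,\Phi',\mu_2)$ to
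\[
(g,g')\mapsto\iint_{N_k\times N_k}\Xi(g^{-1}u\gamma\,\tp u'\,\tp g'^{-1})\,\psi(uu')\,du\,du'.
\]
The outer integrals have compact support. Indeed, the usual support conditions on Whittaker functions bound $h$ and $h'$ from above, while $|\det h\det h'|$ is bounded below.

Jacobians will multiply $\mu_1$ and $\mu_2$ by real powers of $|\cdot|$ as we pass from one space to the next. The two powers are equal, since every construction is symmetric under transposition. We suppress them from the notation. They are fixed by requiring the orbital integrals to transform like $\KK$ on $X_k$, and like $\KK\circ\FF$ on $X_k^\vee$.

An \emph{elementary factor} is a product of terms $\omega(I)$, $|I|^c$ and $\psi(I)$, where each $I$ is an invariant rational function defined over $\Q$.

\begin{lem}\label{reduction}
Fix $d\in F^\times$. The orbits in $X_k$ with invariant $d$ correspond bijectively to the orbits in $X_{k-1}^\vee$. There is a map $R_d$ from test functions on $X_k$ to test functions on $X_{k-1}^\vee$ with the following properties.
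\begin{itemize}
\item[(a)] If two corresponding orbits lie in the open cells, then one is regular exactly when the other is. In that case the orbital integrals of $\phi$ and $R_d\phi$ agree up to an elementary factor.
\item[(b)] If $F$ is nonarchimedean, then $\KK(\phi,\diag(\gamma,d))=\KK(\FF R_d\phi,\gamma)$.
\end{itemize}
\end{lem}

\begin{proof}
In the usual order of the basis, put $c(b)=\left(\begin{smallmatrix}1_{k-1}&b\\0&1\end{smallmatrix}\right)$. A matrix with $(k,k)$ entry $d$ is uniquely of the form $c(b)\diag(g',d)\,\tp c(b')$.

Let $k=2a+1$. The elements $y$ are the $c(b)$ with $b$ supported on the odd coordinates. Let $R_d\phi$ be the integral of $\phi$ over the odd coordinates of $b$ and $b'$. At $g=r(\xi)\diag(m_1,\delta,m_2)\,\tp r(\xi')$ we have $d=\delta+\xi m_2\tp\xi'$. The reduced point has $b=m_2\tp\xi'/d$, the same $m_1$, and $m_2-b\xi m_2$ in place of $m_2$. So $X^{-1}$ changes by a matrix with image in $Fb$, which does not affect $\det(X^{-j}b)$. It follows that
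\[
\Delta_1^\vee=I\Delta_2,\qquad\Delta_2^\vee=I\Delta_1,\qquad I=\pm\det m_2/(d\delta^{a-1}).
\]

Let $k=2a+2$. Every orbit meets the slice of points $(\epsilon,\diag(g',d),\epsilon)$, and two such points are equivalent exactly under $H_{k-1}^\vee\times H_{k-1}^\vee$. Let $R_d\phi$ be the restriction to the slice of the integral of the translates of $\phi$, weighted by the character of the group, over representatives for $(H_{k-1}^\vee\backslash H_k)^2$. The point $g'=y(b)\diag(m_1,\delta,m_2)\,\tp y(b')$ gives, in $X_k$, the two diagonal blocks
\[
\begin{pmatrix}m_1+\delta b\,\tp b'&\delta b\\\delta\,\tp b'&\delta\end{pmatrix},\qquad\begin{pmatrix}m_2&\\&d\end{pmatrix}.
\]
The same relations follow, now with $I=\pm\det m_2/\delta^a$.

In both cases the ratio of $\mu_1(\Delta_1)\mu_2(\Delta_2)$ to $\mu_1^{-1}(\Delta_1^\vee)\mu_2^{-1}(\Delta_2^\vee)$ is $\omega(\Delta_1\Delta_1^\vee)$. The two additive phases differ by an invariant function. This proves (a).

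For (b), write $u=c(b)u_1$ in the definition of $\KK$, and move $c(b)$ to the left of the Jacquet--Shalika variable $s^{-1}$. The character $\psi(b_{k-1})$ becomes $\psi(\epsilon sb)$. For odd $k$ this is the kernel of $\FF$ at $\xi=\epsilon h$.

For even $k$, we first integrate over $(H_k\cap P_k)\backslash H_k$. Then $s$ runs over $(N_{k-1}\cap H_{k-1}^\vee)\backslash H_{k-1}^\vee$, that is, over the products of the odd Jacquet--Shalika variable and an element $r(\xi)$. Write $c(b)=s_1y(-b_0)$, where $b_0$ is the even part of $b$ and $s_1\in H_k$. Moving $y(-b_0)$ back across $s^{-1}$ into $u_1$ cancels the part of $\psi(\epsilon sb)$ that involves $\xi$, by (\ref{heis}). The integral over $s_1$ then completes $R_d$, and the integral over $\xi$ is $\FF$.
\end{proof}

\section{The Unramified Case}

\begin{proof}[Proof of Theorem \ref{main}]
Let $K_0\subset GL_n(\OO)$ consist of the matrices with last row congruent to $(0,\ldots,0,*)$ modulo $\varpi$. Let $e$ and $e'$ be the idempotents of $K_0$ and $\tp K_0$. Put $t=\diag(\varpi,\ldots,\varpi,1)$ and $U=e\pi(t)e$. Since $\pi$ is a full principal series, $\pi^{K_0}$ has dimension $n$.

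For $W\in\pi^{K_0}$ and a partition $\ell$ with at most $n-1$ parts, let $W[\ell]$ be $W(\varpi^\ell)$ divided by the square root of the modular character. After rescaling $U$, the Iwahori factorization gives $(UW)[\ell]=W[\ell+(1^{n-1})]$. For the spherical vector $W^\circ$, the value $W^\circ[\ell]$ is the Schur function $s_\ell(\alpha)$. Let $\alpha^{(i)}$ be $\alpha$ with $\alpha_i$ omitted, and put $u_i=\prod_{j\neq i}\alpha_j$. Expanding the determinant for $s_\ell$ along its last column gives
\begin{equation}\label{schur}
(U^mW^\circ)[\ell]=\sum_i\frac{u_i^{m+1}s_\ell(\alpha^{(i)})}{\prod_{j\neq i}(\alpha_j-\alpha_i)},
\end{equation}
to be read by continuity when parameters coincide.

For $\ell=0$, the generating series of (\ref{schur}) in $m$ is $\prod_i(1-u_ix)^{-1}$. Hence $W^\circ$ generates $\pi^{K_0}$ as a $\mathbb{C}[U]$-module, and this module is $\mathbb{C}[U]/\prod_i(U-u_i)$. Its $u_i$-eigenline is spanned by $W_i=\prod_{j\neq i}(U-u_j)W^\circ$. By (\ref{schur}), $W_i[\ell]=c_is_\ell(\alpha^{(i)})$, where $c_i$ is a monomial in the $\alpha_j$.

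Let $\Phi_0$ be the characteristic function of $(\varpi\OO)^{a-1}\times\OO^\times$. The unramified computation of \cite{JS}, restricted to $P_n$, uses only invariance under $P_n(\OO)$. It shows that $J(W,\Phi_0,\mu)$ is a constant times $\sum W[\ell]\mu(\varpi)^{|\ell|/2}$, summed over partitions whose columns have even length. Put
\[
J_l=J(\cdot,\Phi_0,\mu_l|\cdot|^s)/L(s,\ext\pi\otimes\mu_l).
\]
By (\ref{schur}) and Littlewood's identity, $J_l$ is polynomial in $q_F^{-s}$ on $\pi^{K_0}$, and $J_l(W_i)$ is a nonzero multiple of
\begin{equation}\label{product}
\prod_{j\neq i}\big(1-\alpha_i\alpha_j\mu_l(\varpi)q_F^{-s}\big).
\end{equation}

Let $\Xi_m=e*\delta_{t^m}*e'$. This function is invariant under transposition, and
\[
T(\Xi_m)=(U^m\otimes1)T(\Xi_0)=(1\otimes U^m)T(\Xi_0)
\]
up to a positive constant. The tensor $T(\Xi_0)\in\pi^{K_0}\otimes\pi^{K_0}$ is nondegenerate, because the non-incidence matrix of points and hyperplanes over the residue field is invertible.

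Suppose that (\ref{product}) is nonzero at $s$ for $l=1,2$. Then each $J_l$ generates a $\mathbb{C}[U]$-module containing the whole $u_i$-primary part of the dual of $\pi^{K_0}$. So $(J_1\otimes J_2)T(\Xi_m)\neq0$ at $s$ for some $m$. On the support of $\phi=\Phi_0\otimes\Xi_m\otimes\Phi_0$, the invariant $d$ is a unit and $|\det g|$ is constant.

We apply this to $\tilde\pi$, $\mu_l^{-1}$, $\psi^{-1}$ and $1-s_0$. Let $\varrho$ exchange the two outer blocks. The map $g\mapsto\varrho\,\tp g^{-1}\varrho$, with transposition of the vectors, identifies $X_n^\vee$ with $X_n$ and $d^\vee$ with $d$. Let $\phi^\vee$ correspond to $\phi$. With $\widetilde W(g)=W(w_n\tp g^{-1})$, the local functional equation \cite{CM} is
\[
\frac{J(W,\Phi,\mu|\cdot|^s)}{L(s,\ext\pi\otimes\mu)}
=\frac{J(\varrho\widetilde W,\widehat\Phi,\mu^{-1}|\cdot|^{1-s})}{L(1-s,\ext\tilde\pi\otimes\mu^{-1})}.
\]
The factor of proportionality is found from spherical data. For odd $n$, the function $\Phi$ acts here on $W$ through $r(\xi)$. We take it to be the characteristic function of a large lattice $\mathfrak L$, so that $\widehat\Phi$ acts trivially. Applying the equation in both variables identifies $\mathcal E(s)$ with the polynomial $(J_1\otimes J_2)T(\Xi_m)$ for the dual data at $1-s$.
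\end{proof}

\section{The Archimedean and Ramified Cases}

\subsection{Some Technical Results}

From now on our data depend on a parameter $z$, which runs through a sequence tending to infinity. A quantity is \emph{moderate} if it is at most $z^{O(1)}$, and \emph{negligible} if it is $O(z^{-N})$ for every $N$. We write $\approx$ for equality up to a negligible error. A \emph{frequency} is a moderate $\lambda\in F^\times$ with $|\lambda|\geq z^c$ for some $c>0$. We put $\psi_\lambda(x)=\psi(\lambda x)$, and in this section $\psi_\lambda$ replaces $\psi$ in all constructions.

For archimedean $F$, a Schwartz function is moderate, or negligible, if each of its seminorms is. For nonarchimedean $F$, it is moderate if its size, the radius of its support and the inverse of its radius of constancy are. It is negligible if it vanishes for large $z$.

A moderate function $\phi$ is \emph{localized at} $(x_0,y_0)$ if it is negligible outside each neighborhood of $x_0$, and $\int\phi(x)\psi_\lambda(xy)\,dx$ is negligible outside each neighborhood of $y_0$. We view $y_0$ as a covector at $x_0$. Such a function can be cut off near $x_0$ at a negligible cost. We use the standard rules for wave front sets \cite{Zw,Hf}:
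\begin{itemize}
\item A smooth change of variables, or a partial Fourier transform, moves the point by the associated symplectic map.
\item Multiplication by a smooth function preserves the point. Multiplication by $\psi_\lambda(-h)$ adds $dh$ to the covector.
\item Restriction to a submanifold restricts the covector.
\item Integration along the fibers of a submersion gives a negligible function unless the covector vanishes on the fiber. In that case the result is localized at the image point.
\end{itemize}
They follow from Fourier inversion and nonstationary phase, and they remain valid when the maps vary with $z$ and converge.

We often sum, or integrate, over parameters in a set of moderate size which is bounded in $F$. To see that a sum of negligible terms is negligible, we choose the worst parameter for each $z$ and pass to a subsequence along which it converges. We do this without further comment.

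\subsection{A Chain of Regular Points}

A covector at $g\in GL_k$ is recorded as a matrix $C$, acting by $Yg\mapsto\Tr(CY)$. A covector on $X_k$ or $X_k^\vee$ is \emph{balanced} if it agrees along the orbit with the differential of the phase $\Tr Z+\Tr Z'$.

Let $A$ be a monic polynomial of degree $k$ and $B$ a polynomial of smaller degree, prime to $A$. Let $C_A$ be the matrix of multiplication by $t$ on $F[t]/(A)$ in the basis $1,t,\ldots,t^{k-1}$, and write $C_0$ when $A=t^k$. Let $\Bez(A,B)$ be the coefficient matrix of $(A(x)B(y)-A(y)B(x))/(x-y)$. Thus $\Bez(t^k,B)=B(C_0)w_k$.

Consider the point of $X_k$ with $g=\Bez(A,B)$, and with $\xi=\xi'=\epsilon$ if $k$ is even. Since $C_A$ and $C_0$ agree on the Lie algebra of $P_k$, and $C_Ag=g\,\tp C_A$, the covector $C_A$ extends uniquely to a balanced covector at this point. Call the result $P(A,B)$.

Suppose that $B$ has degree $k-1$ and leading coefficient $d$. Put $A'=B/d$ and $B'=-d\,(A\bmod B)$, and let $b$ be the column of lower coefficients of $A'$. Division with remainder gives
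\begin{equation}\label{euclid}
\Bez(A,B)=c(b)\diag\big(\Bez(A',B'),d\big)\,\tp c(b).
\end{equation}
The upper left block of $c(b)^{-1}C_Ac(b)$ is $C_{A'}$.

Call $(A,B)$ \emph{generic} if $k=0$, or if $\deg B=k-1$, the base point of $P(A,B)$ is regular, and $(A',B')$ is generic. This is a Zariski open condition, unchanged by scaling $B$.

\begin{lem}\label{generic}
For each $k$ there is $B\in\Q[t]$ such that $(t^k,B)$ is generic.
\end{lem}

\begin{proof}
It suffices to satisfy each open condition separately over $\mathbb{C}$. For regularity and even $k$, take $B=1+t$. Then $m_2=w_a$ and $X=C_0-1$, for which $\epsilon$ is cyclic. For odd $k\geq3$, take $B=1+t+ct^{k-1}$. Then $m_2=w_a$, $\xi=\epsilon$, and $X\to C_0-C_0^2$ as $c\to\infty$. In both cases $\Delta_2=\Delta_1$ by symmetry.

For the last condition, let $(t^{k-1},B_1)$ be generic. Take $B=(t^k+\varepsilon B_1)/(t-\alpha)$, where $\alpha$ is a root of the numerator. Then $(A',B')=(B,\varepsilon B_1)$, and $B\to t^{k-1}$ as $\varepsilon\to0$.
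\end{proof}

\begin{lem}\label{chain}
Let $(t^n,B)$ be generic, and let $\Xi$ be localized at $(\Bez(t^n,B),C_0)$ and supported near its base point. For $0\leq k\leq n$ there are functions $\phi_k$ on $X_k\times(F^\times)^{n-k}$, and for $k<n$ functions $\phi_k^\vee$ on $X_k^\vee\times(F^\times)^{n-k}$, all localized over regular points, such that:
\begin{itemize}
\item[(a)] $\phi_0(\gamma)=\iint\Xi(u\gamma\,\tp u')\psi_\lambda(uu')\,du\,du'$;
\item[(b)] $\phi_k^\natural$ is the transform (\ref{fourier}) of $\phi_k^{\vee\natural}$, up to a negligible function;
\item[(c)] $\phi_{k-1}^\vee(\cdot,d)=R_d\phi_k$.
\end{itemize}
\end{lem}

\begin{proof}
Let $Q_n,Q_{n-1},\ldots$ be the points $P(A,B)$ produced by Euclid's algorithm from $(t^n,B)$. Let $Q_{k-1}^\vee$ be the point obtained from $Q_k$ by the reduction of Lemma \ref{reduction}. We also retain the coordinate $d$ and its covector.

We claim that (\ref{fourier}) carries $Q_{k-1}^\vee$ to $Q_{k-1}$. For odd $k$, (\ref{euclid}) shows that $Q_{k-1}^\vee$ has covector $C_{A'}$ in $g'$, and covector $\epsilon$ in $b$ and $b'$. This is the claim.

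For even $k$, (\ref{euclid}) shows that $Q_{k-1}^\vee$ is a translate of $Q_{k-1}$ by elements $y$. It is therefore balanced for both groups. By (\ref{heis}), the part of its covector involving $u$ is
\[
\Tr dZ+d\xi\,b\quad\text{on }X_{k-1},\qquad\Tr dZ-\xi\,db\quad\text{on }X_{k-1}^\vee.
\]
The same holds for $u'$, and this is again the claim.

Each $Q_{k-1}^\vee$ lies in the open cell, so it is regular by Lemma \ref{reduction}(a). By (\ref{euclid}), the function in (a) is localized at the point formed by the retained coordinates.

We now work upward from $\phi_0$. To obtain $\phi_k^\vee$, invert the Fourier transform in (b). Extend the result to the remaining coordinates of the open cell by a bump function of width $|\lambda|^{-1/2}$ and integral one, times $\psi_\lambda(-\Tr Z-\Tr Z')$. To obtain $\phi_{k+1}$, note that in local coordinates $R_d$ is a weighted integral over some of the variables. Multiply $\phi_k^\vee$ by such a bump function in those variables, and divide by the weight. These functions are localized at $Q_k^\vee$ and $Q_{k+1}$.
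\end{proof}

\subsection{A Lower Bound for the Bessel Distribution}

Let $\pi$ be unitary and generic, with $\psi$-Whittaker functional $\ell$. Put $t_\lambda=\diag(\lambda^{n-1},\ldots,\lambda,1)$. Then $\ell_\lambda=\ell\circ\pi(t_\lambda)$ is a $\psi_\lambda$-Whittaker functional. Summing over an orthonormal basis, define
\[
j(\Xi)=\sum_e\ell_\lambda(\pi(\Xi)e)\,\overline{\ell_\lambda(\pi(w_n)e)}.
\]
For archimedean $F$ we take $\lambda$ real, with its ordinary absolute value.

\begin{lem}\label{howe}
Let $g_0=B(C_0)w_n$ be invertible. There is a function $\Xi$ localized at $(g_0,C_0)$, depending only on $\lambda$, such that $|j(\Xi)|\geq|\lambda|^{-O(1)}$.
\end{lem}

\begin{proof}
For archimedean $F$ and $Y$ in the Lie algebra, put
\[
\widetilde Y=|\lambda|^{-1}\big(\pi(Y)-d\psi_\lambda(\Tr C_0Y)\big).
\]
Say that a vector $u$ has property (H) if $\|\widetilde Y_1\cdots\widetilde Y_mu\|\ll|\lambda|^{c-m/2}$ for all $m$, with $c$ independent of $m$. For nonarchimedean $F$, property (H) means that $u$ has moderate norm and $\pi(1+Y)u=\psi_\lambda(\Tr C_0Y)u$ for $|Y|\leq c|\lambda|^{-1/2}$.

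We first find $u_0$ with (H) and $\ell_\lambda(u_0)=1$. In the nonarchimedean case, fix $u$ with $\ell(u)=1$. For large $\lambda$, the vector $\pi(t_\lambda^{-1})u$ is fixed by the lower triangular part of the congruence subgroup in (H). Its average against $\psi_\lambda^{-1}$ over the upper unipotent part is then $u_0$, by the Iwahori factorization.

In the archimedean case, consider Kirillov functions given on the lower triangular part of $P_n$ by $\beta(|\lambda|^{1/2}(p-1))$, with $\beta$ in a bounded subset of $C_c^\infty$. Call this class $\mathcal C$. Compactly supported functions embed continuously in the Kirillov model (\cite[Proposition 5]{Ja}, \cite{Ke}). So $\mathcal C$ consists of smooth vectors with Sobolev norms $|\lambda|^{O(1)}$. Direct differentiation gives $\widetilde Y\mathcal C\subset|\lambda|^{-1/2}\mathcal C$ for $Y\in\mathrm{Lie}(P_n)$.

The coefficients of the Capelli determinant act on $\pi$ by fixed scalars. Expand this determinant along its last row, and divide each coefficient by the power of $\lambda$ given by its degree. We obtain
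\[
\widetilde E_{nj}=\varrho_j+\sum_l\widetilde E_{nl}\,\varrho_{jl},
\]
where $\varrho_j,\varrho_{jl}$ are polynomials without constant term in $\lambda^{-1}$ and the $\widetilde Y$, $Y\in\mathrm{Lie}(P_n)$. For $F=\mathbb{C}$ we do this in both factors of the complexified Lie algebra. Substituting this identity into itself $M$ times gives
\[
\widetilde E_{nj}\mathcal C\subset|\lambda|^{-1/2}\mathcal C+|\lambda|^{-M/2}\sum_l\widetilde E_{nl}\mathcal C.
\]
As $M$ is arbitrary, every member of $\mathcal C$ has (H). We choose $\beta(0)=1$.

Next, suppose that $u$ has (H), and let $W_u$ be its Whittaker function. We claim that $W_u$ and its derivatives are negligible in $L^2(N_n\backslash P_n)$ away from the identity. Write a point as $ak$, by the Iwasawa decomposition of $GL_{n-1}$. Let $D$ be the norm of the strictly lower triangular part of $a^{-1}C_0a-kC_0k^{-1}$. Comparing the left and right actions of $N_n$ gives
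\[
D^m|W_u(ak)|\ll\max|\widetilde Y_1\cdots\widetilde Y_mW_u(ak)|.
\]
In the nonarchimedean case it gives $D\ll|\lambda|^{-1/2}$ on the support.

So it remains to see that $D\to0$ forces $ak\to1$. For any limit $k$, the row $\epsilon$ is cyclic for $kC_0k^{-1}$. This matrix vanishes below the subdiagonal, so its subdiagonal entries are nonzero, and $a$ converges. For the limit $g=ak$, the matrix $gC_0g^{-1}-C_0$ is upper triangular. The rows of $g^{-1}$ are the $\epsilon(gC_0g^{-1})^i$, so $g\in N_n$. This proves the claim.

Put $u=\pi(w_n)u_0$ and $u_1=\pi(g_0)u=\pi(B(C_0))u_0$. Property (H) holds for $u_1$, and uniformly for its translates by elements within $|\lambda|^{-1/2}$ of the identity. Near the identity write $g=vp\zeta$, where $v\in N_n$, $p\in P_n$ is lower triangular, and $\zeta$ differs from $1_n$ only in the last row. Set
\[
\Xi(gg_0)=\overline{W_{u_1}(g)}\,\beta_1(v)\beta_2(p)\beta_3(\zeta),
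\]
divided by the Jacobian of these coordinates. Here $\beta_1,\beta_3$ are bump functions of width $|\lambda|^{-1/2}$ and integral one, and $\beta_2$ is a fixed cutoff equal to one near the identity. By (H) and the claim, $\Xi$ is localized at $(g_0,C_0)$.

The inner product of $L^2(N_n\backslash P_n)$ is $GL_n$-invariant on $\pi$ \cite{Bn,Ba}. So the claim gives $\ell_\lambda(\pi(\Xi)e)=\langle e,cu+u'\rangle$ for all $e$. Here $u'$ is negligible in every Sobolev norm, and $c\geq|\lambda|^{-O(1)}$ comes from normalizing the inner product. Hence $j(\Xi)\approx c$.
\end{proof}

\section{A Summation Formula}

\subsection{Setup}\label{sumsetup}

Now let $F$ be a number field, and let $\pi,f,\chi$ be as in the introduction. Let $S_\Q$ be a finite set of places of $\Q$ containing $\infty$, at least one prime, and all primes at which $F$, $\pi$, $f$ or $\chi$ ramifies. Let $S$ be the set of places of $F$ above $S_\Q$. Let $\psi$ be the standard character of $\A_\Q/\Q$ composed with the trace.

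Let $\tau$ be the unitary representation attached to $f$. We define characters $\mu_1,\mu_2$ of $\A_\Q^\times$ whose product is the central character of $\tau$. At $p\notin S_\Q$ and at $\infty$, they induce a principal series containing $\tau_p$. At the primes of $S_\Q$ they are otherwise arbitrary, and we choose them so that $\mu_1(-1)=\mu_2(-1)=1$ globally. Over $F$ we compose them with the norm and multiply by $\chi|\cdot|^\sigma$, with $\sigma$ real. Then $\omega=\mu_1\mu_2$ is trivial on $F^\times$. Consequently, at a rational point, the product of an elementary factor over all places is one.

An element of $F$ is \emph{moderate} if its height is. A function $\phi=\otimes\phi_\nu$ is \emph{moderate} if its factors in $S$ are moderate, its supremum is moderate, and there is an integer $D\leq z^{O(1)}$ with the following property. For $\nu\notin S$ prime to $D$, $\phi_\nu$ is the characteristic function of the integral points. For the other $\nu\notin S$, it is constant modulo $D$ and supported on points with coordinates in $D^{-1}\OO_\nu$. On $GL_k$ the coordinates include $\det g^{-1}$. We take $\lambda\in\Q^\times$ to be moderate and a frequency at every place of $S$.

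Let $\mathfrak x_a$ be the space of triples $(X,b,\xi)$, with $X$ an $a\times a$ matrix. The group $GL_a$ acts by $(g^{-1}Xg,g^{-1}b,\xi g)$. A point is regular if $\Delta_1=\det(\xi X^j)$ and $\Delta_2=\det(X^jb)$ are nonzero. Regular orbits are free and closed. They are parametrized by pairs of coprime polynomials
\[
q(t)=\det(t-X),\qquad p(t)=q(t)\,\xi(t-X)^{-1}b.
\]
For monic $q\in F[t]$ of degree $a$, put
\[
\Theta_q(\phi)=\sum_x\int_{GL_a(\A_F)}\big(\phi\cdot\mu_1(\Delta_1)\mu_2(\Delta_2)\big)(xg)\,dg,\qquad\Theta=\sum_q\Theta_q,
\]
where $x$ runs over the regular rational orbits with characteristic polynomial $q$. Since $\Delta_1\Delta_2$ is invariant, twisting both $\mu_l$ by one idele class character does not change $\Theta_q$.

For moderate $q$ and $\phi$ there is a fixed Schwartz seminorm such that
\begin{equation}\label{trivial}
|\Theta_q(\phi)|\leq z^{O(1)}\|\phi_\infty\|.
\end{equation}
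Indeed, $g^{\pm1}$ is recovered from the matrices $(X^jb)$ and $(\xi X^j)$ at $x$ and at $xg$. So it is bounded by a power of the size of these points and of $|\Delta_1\Delta_2|_\nu^{-1}$. The product formula bounds the latter, and $p$ runs through a lattice of moderate denominator. The same argument applies to $\Theta$. Let
\[
\widehat\phi(X,b,\xi)=\mathsf F\phi(X,b,\xi)=\iint\phi(X,b',\xi')\,\psi_\lambda(\xi b'+\xi'b)\,db'\,d\xi'.
\]
Write a point with its covector as $P=(X,b,\xi;Y,b^*,\xi^*)$, where $b^*$ is dual to $\xi$ and $\xi^*$ to $b$. The transform moves it to $\widehat P=(X,b^*,\xi^*;Y,-b,-\xi)$. Call $P$ \emph{nondegenerate} if the base points of $P$ and $\widehat P$ are both regular.

\begin{prop}\label{voronoi}
Let $q$ and $\phi$ be moderate, with $\phi_\nu$ localized at a nondegenerate point for each $\nu\in S$. Then $\Theta_q(\phi)\approx\Theta_q(\widehat\phi)$.
\end{prop}

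We may assume that $q$ converges at each $\nu\in S$ to the characteristic polynomial $q_\nu$ of the base point, since otherwise both sides are negligible. The statement for all $\Theta_q$ is equivalent to the statement for $\Theta$. Only moderately many $q$ contribute, and a moderate congruence condition outside $S$ isolates any one of them.

\subsection{The Separable Case}

\begin{lem}\label{separable}
Suppose that every $q_\nu$ is separable.
\begin{itemize}
\item[(a)] Proposition \ref{voronoi} holds if $F=\Q$ and $q_\infty$ has only real roots.
\item[(b)] It holds for any $F$, provided that the full proposition holds over $\Q$.
\end{itemize}
\end{lem}

\begin{proof}
Let $E=F[t]/(q)$. Identify both vector spaces with $E$ by the trace form, and compose $\mu_l$ with the norm. For a Schwartz--Bruhat function $\Phi$ on $\A_E^2$, put
\[
K_\Phi(p)=|p|^{1/2}\int_{\A_E^\times}\Phi(x,p/x)\,\mu_2(x)\mu_1(p/x)\,d^\times x,\qquad\theta(\Phi)=\sum_{p\in E^\times}K_\Phi(p).
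\]
We claim that the proposition for $q$ is equivalent to
\begin{equation}\label{etale}
\theta(\Phi)\approx\theta(\widehat\Phi)
\end{equation}
for all moderate $\Phi$ localized at points whose four coordinates are invertible.

In one direction, $\Theta_q(\phi)$ is a weighted integral, over $g\in\A_E^\times\backslash GL_a(\A_F)$, of $\theta$ applied to the translate of $\phi$ by $g$. A lattice stable under an order is commensurable with one stable under the maximal order, with index bounded by a power of the discriminant. So $g$ runs over a set of moderate volume with moderate representatives, bounded at $S$.

Conversely, at the places of $S$ and those dividing a suitable moderate integer, extend $\Phi$ to nearby $X$ along a local section of the conjugation map. Multiply by a bump function in $X$, shrinking with $z$ at $S$. This gives a moderate localized $\phi$ for which the pairs $\Theta_q(\phi),\Theta_q(\widehat\phi)$ and $\theta(\Phi),\theta(\widehat\Phi)$ differ by the same nonzero factor, moderate together with its inverse. The claim follows.

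Statement (\ref{etale}) does not refer to the base field. For a suitable fixed $\beta\in F$, the element $t+\beta$ generates $E$ over $\Q$, and its characteristic polynomial has separable limits at $S_\Q$. This proves (b).

In case (a), $E$ is a product of totally real fields. By \cite[Theorem 1.2]{Di}, $f$ has a cuspidal base change to every totally real field. By \cite{Ca,Ta}, its local components are the local base changes of $\tau$. So we have a cuspidal representation $\Pi$ of $GL_2(\A_E)$. Cut $\Phi_\nu$ off away from the axes for $\nu\in S$. Then $K_\Phi$ belongs to the $\psi_\lambda$-Kirillov model of $\Pi$. By automorphy, $\sum_pK_\Phi(p)$ is unchanged by the Weyl element.

The Weyl element acts on Mellin transforms by $\gamma(\frac12,\Pi\otimes\eta,\psi_\lambda)$. By Tate's functional equation, $K_\Phi\mapsto K_{\widehat\Phi}$ acts by $\gamma(\frac12,\mu_1\eta,\psi_\lambda)\gamma(\frac12,\mu_2\eta,\psi_\lambda)$. These factors agree outside $S$ and at infinity. At a finite place above $S$, they agree once the conductor of $\eta$ exceeds a fixed bound \cite[Proposition 3.8]{JL}. The bound is uniform, because only finitely many local extensions occur.

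The components of smaller conductor vanish for large $z$. Indeed, at such a place $K_\Phi$ and $K_{\widehat\Phi}$ are supported in a fixed compact set. Their Mellin transforms are thus Laurent polynomials of bounded degree in $\eta(\varpi)$. The factor relating them is $\eta(\lambda)^2$ times one of finitely many rational functions, up to a constant. Since $|\lambda|\to\infty$, both transforms must be zero. Hence the Weyl element takes $K_\Phi$ to $K_{\widehat\Phi}$, which proves (\ref{etale}).
\end{proof}

\subsection{Proof of Proposition \ref{voronoi}}

By Lemma \ref{separable}, it suffices to prove the proposition over $F$ under the assumption that it holds when all $q_\nu$ are separable and split at the archimedean places. We then apply this first to $\Q$ and afterwards to $F$. We use induction on $a$, the case $a=0$ being trivial.

\medskip\noindent\emph{Step 1: the Fourier transform in $X$.}
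Let $\mathsf G$ be the transform with kernel $\psi_\lambda(\Tr XY)$. It commutes with $\mathsf F$. Suppose that $P$ has a regular base point with $e=\xi b\neq0$. Conjugate so that $b=\tp\epsilon$ and $\xi=e\epsilon$, and write
\[
X=\begin{pmatrix}X_1&b_1\\\xi_1&x\end{pmatrix},\qquad Y=\begin{pmatrix}Y_1&b_1^*\\\xi_1^*&x^*\end{pmatrix}.
\]
This defines a point $P_1$ for $\mathfrak x_{a-1}$. Call $P$ \emph{admissible} if $P_1$ is nondegenerate and $\widehat{P_1}$ is admissible. For $a=0$ there is no condition. Admissibility is Zariski open, and is unchanged by scaling $Y$, $b$ or $\xi$. By induction, it implies that $(Y,b,\xi)$ is regular. We claim that
\begin{equation}\label{G}
\Theta(\phi)\approx\Theta(\mathsf G\phi)
\end{equation}
if $\phi$ is localized at admissible points.

We have $\Delta_1=\pm e^a\Delta_1(X_1,\xi_1)$ and $\Delta_2=\pm\Delta_2(X_1,b_1)$. The orbits with $e=0$ do not contribute, because of a finite place in $S$. Therefore
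\[
\Theta(\phi)=\sum_{e\in F^\times}\mu_1(e)^a\int_{GL_{a-1}(\A_F)\backslash GL_a(\A_F)}\sum_{x\in F}\Theta(\phi_{e,g,x})\,\mu_1\mu_2^{-1}(\det g)\,dg,
\]
where $\phi_{e,g,x}(X_1,b_1,\xi_1)=\phi((X,\tp\epsilon,e\epsilon)g)$. The same formula holds for $\mathsf G\phi$. The parameters that contribute are moderate. Now apply Poisson summation in $x$, the proposition for $a-1$ in $(b_1,\xi_1)$, and (\ref{G}) for $a-1$ in $X_1$. The composite of the three transforms is $\mathsf G$, which proves (\ref{G}).

\medskip\noindent\emph{Step 2: existence of admissible points.}
If the covector at some $\nu$ does not vanish along the orbit, then the orbital integrals of $\phi_\nu$ and $\widehat\phi_\nu$ are negligible, and there is nothing to prove. So we consider only covectors that vanish along the orbit. At a regular point, such a covector is the differential of
\[
\Tr\vartheta(X)+\xi\rho(X)b
\]
for unique polynomials with $\vartheta(0)=0$, $\deg\vartheta\leq a$ and $\deg\rho<a$. Up to conjugation, the points over a given $q$ are thus the triples $(p,\rho,\vartheta)$ with $p$ invertible modulo $q$. They form an open subset of an affine space. Nondegeneracy means that $\rho$ is invertible modulo $q$. The map $P\mapsto\widehat P$ is an automorphism of the nondegenerate part, and it sends $(p,\rho)$ to $(\rho^2p,-1/\rho)$.

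We claim that over an algebraically closed field of characteristic zero, every $q$ has an admissible point of this kind. We may work over $\mathbb{C}$. Let $x_0$ be a root of $q$. By induction and irreducibility, there is a nondegenerate $P_1=(p_1,\rho_1,\vartheta_1)$ over $q/(t-x_0)$ with $\widehat{P_1}$ admissible. For small $\varepsilon$, let $x$ be a root of $q+\varepsilon p_1$ near $x_0$, and put $q_1=(q+\varepsilon p_1)/(t-x)$. The same triple over $q_1$ still has these properties, and it keeps them when we scale $b_1$ by $\varepsilon$ and $\xi_1^*$ by $\varepsilon^{-1}$. The matrix $X$ built from this point and $x$ has characteristic polynomial $(t-x)q_1-\varepsilon p_1=q$. Since $e$, $x$ and the invariants of $\mathfrak x_{a-1}$ are coordinates on the space of orbits, the covector extends as required. This proves the claim.

\medskip\noindent\emph{Step 3: good points.}
Call a nondegenerate point $P$ over $q_\nu$ \emph{good} if $P$ and $\widehat P$ are admissible and $Y$ has distinct eigenvalues, all real if $\nu$ is real. If $\phi$ is localized at good points, then (\ref{G}) and our assumption give
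\[
\Theta(\phi)\approx\Theta(\mathsf G\phi)\approx\Theta(\mathsf F\mathsf G\phi)\approx\Theta(\mathsf F\phi).
\]
So the proposition holds at good points.

Good points exist over every $q_\nu$. The differential of $\frac12\Tr X^2+\xi Xb$ has $Y=X+b\xi$, with characteristic polynomial $q_\nu-p$. We can choose $p$ prime to $q_\nu$ so that this polynomial has distinct roots in $F_\nu$. That condition is open, and the others hold on a dense set by Step 2. Hence the values of $\rho p$ at good points form a nonempty open set $U_\nu$ of units of $F_\nu[t]/(q_\nu)$. It is stable under $F_\nu^\times$, by scaling the covector.

\medskip\noindent\emph{Step 4: moving to a good point.}
For $w\in F[t]$, let $\mathsf n(w)$ be multiplication by $\psi_\lambda(-\xi w(X)b)$. It preserves $\Theta_q$ and replaces $\rho$ by $\rho+w$. Multiplication by $\psi_\lambda(-\Tr w(X))$ preserves both sides of the proposition and replaces $\vartheta$ by $\vartheta+w$.

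If $w$ is prime to every $q_\nu$, the substitution $b\mapsto w(X)b$ replaces $(p,\rho)$ by $(p/w,w\rho)$. It multiplies the two sides by $\mu_2^{-1}(\det w(X))$ and $\mu_1(\det w(X))$. These are equal, because $\det w(X)\in F^\times$. Only the fiber over $q$ matters here. So we make the substitution only at $S$ and at the finitely many places where it changes $\phi$ on that fiber, and we cut off near $q$ at those places. The result is moderate.

By weak approximation, the last two operations move $P$ to a good point at every $\nu\in S$, provided that $\rho p\in U_\nu$. So the proposition holds in that case.

Next let $w$ be invertible modulo $q$, and let $1/w$ denote a polynomial inverse. On the fiber over $q$, the operator $\mathsf F\mathsf n(w)\mathsf F^{-1}$ is convolution with $\psi_\lambda(\xi w(X)^{-1}b)$, up to the factor $|\det w(X)|^{-1}=1$. Expanding the quadratic phase writes it as $\mathsf F\mathsf n(-1/w)$, followed by dilation of both vectors by $-1/w$, followed by $\mathsf n(-1/w)$. The last two operations preserve $\Theta_q$, since $\omega$ is automorphic. Thus
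\begin{equation}\label{bruhat}
\Theta_q(\mathsf F\mathsf n(w)\mathsf F^{-1}\phi)=\Theta_q(\mathsf F\mathsf n(-1/w)\phi).
\end{equation}

Finally, let $P$ be any nondegenerate point. Every vector is a difference of two elements of a nonempty open cone. So at each $\nu$ we can write $1/(\rho p)=1/u_1-1/u_2$ with $u_1,u_2\in U_\nu$. Choose $w\in F[t]$ close to $u_1/p-\rho$ at each $\nu$. Then $w$ is invertible, and both $p(\rho+w)$ and $-\rho p(\rho+w)/w$ lie in $U_\nu$. These are the values of $\rho p$ for $\mathsf n(w)\phi$ and for $\mathsf n(-1/w)\widehat\phi$. Using (\ref{bruhat}) in the middle, we get
\[
\Theta_q(\phi)=\Theta_q(\mathsf n(w)\phi)\approx\Theta_q(\mathsf F\mathsf n(w)\phi)
=\Theta_q(\mathsf F\mathsf n(-1/w)\widehat\phi)\approx\Theta_q(\mathsf n(-1/w)\widehat\phi)=\Theta_q(\widehat\phi).
\]
This completes the proof.\qed

\section{The Global Theory}

\subsection{The Partial $L$-function}

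For $\nu\notin S$ above $p$, let $\alpha_{1,\nu},\ldots,\alpha_{n,\nu}$ be the Satake parameters of $\pi_\nu$, and let $N\nu$ be the residue cardinality. Let $\beta_{1,p},\beta_{2,p}$ be the Satake parameters of $f$. They have absolute value one by Deligne's theorem. Put $\beta_{l,\nu}=\chi_\nu(\varpi_\nu)\beta_{l,p}^{[F_\nu:\Q_p]}$ and
\[
L^S(s)=L^S(s,\ext\pi\times f\otimes\chi)=\prod_{\nu\notin S}\ \prod_{i<j}\ \prod_{l=1}^2\big(1-\alpha_{i,\nu}\alpha_{j,\nu}\beta_{l,\nu}N\nu^{-s}\big)^{-1}.
\]

\begin{thm}\label{global}
Let $F$ be a number field, $\pi$ a unitary cuspidal representation of $GL_n(\A_F)$ with $n\geq2$, $\chi$ a unitary idele class character, and $f$ a holomorphic newform over $\Q$ of weight at least two. Let $S$ be as in Section \ref{sumsetup}. Then $L^S(s,\ext\pi\times f\otimes\chi)$ continues meromorphically to $\mathbb{C}$. It has at most finitely many poles, and they lie on $\Re(s)=1$.

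Moreover, if $s_0$ is a pole, then for every $\nu\notin S$ and every $i$ there are $j\neq i$ and $l$ such that
\begin{equation}\label{cover}
\alpha_{i,\nu}\alpha_{j,\nu}\beta_{l,\nu}=N\nu^{s_0-1}.
\end{equation}
\end{thm}

\noindent Remark: Poles can occur. For example, let $n=2$ and let $f$ have complex multiplication by $F$. Then $L^S(s)$ is a product of two Hecke $L$-functions, and a suitable $\chi$ makes one of them a zeta function.

\subsection{Setup}

Fix a place $v\notin S$, above a prime $p$, and a function $\phi_v^\vee$ as in Theorem \ref{main}. Let $\mathcal E(s)$ be its Laurent polynomial, formed with the parameters $\beta_{l,v}$. Fix a large $\sigma$, and $\eta\in C_c^\infty(\mathbb{R}_+)$ with Mellin transform $\widehat\eta$. Let $m_\infty$ be the number of archimedean places, and put
\[
H(t)=\widehat\eta(1-it)\,\widehat\eta(it)^{m_\infty},\qquad
I(Y)=\int_{\mathbb{R}}H(t)\,\mathcal E(\sigma+2it)\,L^S(\sigma+2it)\,Y^{it}\,dt.
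\]
We will show that $I(Y)$ decays rapidly as $Y\to\infty$.

Let $M$ be the product of the primes in $S_\Q$. We use three parameters: an integer $z$ prime to $Mp$, a number $L$, and a power $\Lambda$ of $M$. They satisfy
\[
L\asymp Y^{\varepsilon},\qquad\Lambda\asymp Y^{\varepsilon'},\qquad0<\varepsilon'\leq\varepsilon,
\]
where $\varepsilon$ is small and fixed. The value of $z$ is specified in Lemma \ref{spectral}, and $\log z\asymp\log Y$. Exponents written $O(1)$ do not depend on $\varepsilon'$, or on the integer $N$ below. Take $\lambda=(1+p\Lambda^2)/\Lambda$. It is a frequency at every place of $S$ and a unit at $p$.

At $\nu\in S$, let $\Xi_\nu$ be the function of Lemma \ref{howe}, for a polynomial $B$ from Lemma \ref{generic}. At archimedean $\nu$ we replace it by
\[
g\mapsto\eta(|\det g|_\nu/y_\nu)\int_0^\infty\Xi_\nu(xg)\,\omega_{\pi_\nu}(x)\,d^\times x,\qquad y_\nu\in[1,2].
\]
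On $\pi_\nu\otimes|\det|^{it}$ this acts as a constant times $\widehat\eta(it)y_\nu^{it}$ times the original $\pi_\nu(\Xi_\nu)$. A partition of unity in $|\det g|$, of mesh $|\lambda|^{-1/2}$, splits it into moderately many functions. Lemma \ref{chain} applies to each of them, with $B$ rescaled.

Let $S'$ consist of $S$ and the places above $p$. For an ideal $\mathfrak m$ prime to $S'$, let $\Xi_{\mathfrak m}$ be the spherical function outside $S\cup\{v\}$ whose eigenvalue on an unramified $\pi'$ is the $\mathfrak m$-th coefficient of $L^{S'}(s,\pi'\times\tilde\pi)$. It has size $N\mathfrak m^{O(1)}$, and is supported on integral matrices of determinant $\mathfrak m$. Put
\[
\Xi_L=L^{-1}\sum_{\mathfrak m}\eta(N\mathfrak m/L)\,\Xi_{\mathfrak m}.
\]
Outside $S$, form the product of $\phi_v^\vee$, $\Xi_L$ and, for even $n$, the characteristic functions of the integral vectors away from $v$. Replace $g$ by $zg$, and call the result $\phi^{\vee S}$. Put $\phi^S=\FF\phi^{\vee S}$, using $\psi$. Let $\Xi$ be the function on $GL_n(\A_F)$ which is $\Xi_\nu(t_\lambda^{-1}gt_\lambda^{-1})$ at $\nu\in S$, and is the matrix factor of $\phi^S$ outside $S$.

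Take the $\psi$-Whittaker coefficient in both variables of the kernel
\[
K(g,g')=\sum_{\gamma\in GL_n(F)}\Xi(g^{-1}\gamma\,\tp g'^{-1}).
\]
Evaluate it at the identity in $S$, and apply $J(\cdot,\Phi,\mu_1)\otimes J(\cdot,\Phi',\mu_2)$ outside $S$. Call the result $\mathcal I$.

\begin{lem}\label{spectral}
For large $Y$ we can choose $z$ and the $y_\nu$ so that, for every $N$,
\[
\mathcal I=c\,I(Y)+O\big(z^{O(1)}L^{-N}\Lambda^{O_N(1)}\big),\qquad|c|\geq z^{-O(1)}.
\]
\end{lem}

\begin{proof}
Decompose $L^2(GL_n(F)\backslash GL_n(\A_F))$ into irreducible representations $\pi'$. Each has the Satake parameters of an isobaric sum of cuspidal representations \cite{MW}. The function $\Xi_L$ acts on $\pi'$ by
\[
\frac1{2\pi i}\int L^{S'}(s,\pi'\times\tilde\pi)\,\widehat\eta(s)L^{s-1}\,ds.
\]
By Rankin--Selberg theory \cite{JPSS,MW}, the integrand is entire unless $\pi'=\pi\otimes|\det|^{it}$. In that case it has one simple pole, at $1-it$. In vertical strips the $L$-function is polynomially bounded in $s$ and in the analytic conductor.

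Move the contour to $\Re(s)=1-N$. If $\pi'(\Xi)\neq0$, the finite conductor of $\pi'$ is $\Lambda^{O(1)}$. Powers of the archimedean conductor are absorbed by applying the center of the enveloping algebra to $\Xi$. So, by the Sobolev inequality, the shifted integrals contribute to $K(g,g')$ at most
\[
(z\|g\|\|g'\|)^{O(1)}L^{-N}\Lambda^{O_N(1)}.
\]
On the support of a Jacquet--Shalika integrand outside $S$, we have $\|g\|\ll|\det h|^{-O(1)}$. For large $\sigma$ this bound can therefore be integrated, and it gives the error term.

The residues give an integral over $t$, with weight $\widehat\eta(1-it)L^{-it}$, of a product of local terms. The places outside $S$ contribute $\mathcal E(\sigma+2it)L^S(\sigma+2it)$. The places in $S$ contribute $\widehat\eta(it)^{m_\infty}$ times the numbers bounded below in Lemma \ref{howe}. The remaining dependence on $t$ is the $it$-th power of $z^{n[F:\Q]}L^{-1}\prod y_\nu$ times a positive number of size $\Lambda^{\pm O(1)}$ that depends only on $\lambda$. We choose $z$ and the $y_\nu$ to make this product equal to $Y$.
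\end{proof}

\subsection{The Geometric Side}

Conjugation by the rational matrix $t_\lambda$ normalizes $N_n$, $H_n$ and $H_n^\vee$. It carries the constructions for $\psi$ to those for $\psi_\lambda$, up to factors $\Lambda^{O(1)}$. We make this change and keep the notation. At a finite place of $S$, the function $\Xi_\nu$ is supported on matrices $u\gamma\,\tp u'$ with $\gamma$ diagonal, by (\ref{euclid}). So the Bruhat decomposition expresses $\mathcal I$ as a moderate linear combination of moderately many sums
\begin{equation}\label{kuz}
\sum_{\gamma\in(F^\times)^n}\phi_{0,S}(\gamma)\,\KK(\phi^S,\gamma).
\end{equation}
Here $\phi_{0,S}$ is as in Lemma \ref{chain}, and $\phi^S$ is now a moderate function involving a single $\mathfrak m$.

For a function $\phi$ on $X_k(\A_F)$ or $X_k^\vee(\A_F)$, let $\Sigma(\phi)$ be the sum of its orbital integrals over the regular rational orbits. Normalizing $m_2$ by the second copy of $GL_a$ gives
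\begin{equation}\label{slice}
\Sigma(\phi)=\sum_{q,\delta}\int_{GL_a(\A_F)}\Theta_q(\phi_{m,\delta})\,\mu_2(\det m)^{-1}dm,
\end{equation}
where $\phi_{m,\delta}(X,b,\xi)$ is
\[
\phi^\natural\big(Xm,\delta,m,\xi,\tp(m^{-1}b)\big)\ \text{ on }X_k,\qquad
\phi^\natural\big(Xm,\delta,m,b,\tp(\xi m)\big)\ \text{ on }X_k^\vee.
\]
On $X_k^\vee$ we have used that $\omega$ is trivial on the product of the two determinants. In these coordinates (\ref{fourier}) becomes $\mathsf F$, for the frequency $\pm\lambda$. Its Jacobian $|\det m|$ is the suppressed power of the absolute value.

Suppose that $\phi$ is moderate, and is supported at $S$ near points of the open cell. Then all the parameters in (\ref{slice}) are moderate. Indeed, $\det m_2$ and $\delta\det m_2$ are minors of $g$. Their squares divided by $\det g$ are the nonzero rational invariants $1/(\delta\det X)$ and $\delta/\det X$. These are bounded at $S$ and have moderate denominators, so they are moderate. This bounds $\delta^{\pm1}$, $m^{\pm1}$ and $q$. The restriction of $\phi_{m,\delta}$ to the fiber over $q$ then extends to a moderate function on $\mathfrak x_a$, by cutting off near $q$ at finitely many places.

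\begin{lem}\label{unfold}
The sum (\ref{kuz}) differs negligibly from $\Sigma(\phi_{n,S}\otimes\phi^S)$.
\end{lem}

\begin{proof}
By Lemma \ref{reduction}(a) and the support conditions at $S$,
\[
\Sigma(\phi)=\sum_{d\in F^\times}\Sigma(R_d\phi)
\]
at each stage of the chain. Moderately many $d$ contribute, and each is moderate. Outside $S$, the functions $R_d\phi$ and $\FF R_d\phi$ are moderate. To see this for even $k$, choose the representatives $h$ in $F_\nu^\times GL_{k/2}(\OO_\nu)$. The support of $\phi$ bounds the two scalars above, and the equation $d=\xi g_{22}\tp\xi'$ bounds them below.

At $S$, both $\phi_{k-1}^\vee$ and $\phi_{k-1}$ are localized over regular points. So the corresponding point for $\mathfrak x_a$ is nondegenerate. By (\ref{slice}) and Proposition \ref{voronoi},
\[
\Sigma\big(\phi^\vee_{k-1,S}\otimes R_d\phi^S\big)\approx\Sigma\big(\phi_{k-1,S}\otimes\FF R_d\phi^S\big).
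\]
We repeat this for $k=n,\ldots,1$. By Lemma \ref{reduction}(b), the final sum is (\ref{kuz}).
\end{proof}

\begin{lem}\label{decay}
For every $N$, we have $\Sigma(\phi_{n,S}\otimes\phi^S)\ll z^{O(1)-N/3}\Lambda^{O_N(1)}$.
\end{lem}

\begin{proof}
It suffices to bound a single term $\Theta_q(\phi)$ of (\ref{slice}). Let $\phi^\vee$ be the inverse transform of $\phi$. In the coordinates of $\mathfrak x_a$,
\[
d^\vee=\delta^{-1}+\xi X^{-1}b,
\]
where $\delta^{-1}$ is omitted for even $n$. On the support of $\phi^\vee$, this function is a unit at $v$. At the other places outside $S$ it lies in $(z/D)\OO_\nu$, for an integer $D\leq(L\Lambda)^{O(1)}$ prime to $p$. At $S$ it is bounded, apart from negligible tails.

Choose a power $M_1\asymp z^{1/2}$ of $M$, and put $\varkappa=DM_1/z$. This is a unit at $v$, and is at most a negative power of $z$ at each place of $S$. If $\varepsilon$ is small enough, then $\varkappa\leq z^{-1/3}$. Let $\mathfrak p$ be the prime ideal of $v$. For a fixed nonzero $\beta\in\mathfrak p^{-1}$, let $\phi_\beta$ be the transform of $\psi(\varkappa\beta d^\vee)\phi^\vee$. We claim that
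\begin{equation}\label{invariance}
\Theta_q(\phi_\beta)\approx\Theta_q(\phi).
\end{equation}

To see this, use the frequency $\lambda'=\lambda^2/\varkappa$. Since $|\lambda'/\lambda|_\nu\to\infty$ for $\nu\in S$, the function $\phi$ is now localized at a regular point with covector zero. We have $\psi(\varkappa\beta/\delta)=1$. So, on the fiber over $q$ and for the frequency $\lambda'$, we have $\phi_\beta=\mathsf F\mathsf n(w)\mathsf F^{-1}\phi$ with $w(X)=-\beta X^{-1}$. The function $\mathsf n(-1/w)\phi$ is localized at a point with $\rho(X)=X/\beta$, which is nondegenerate. Now (\ref{bruhat}) and Proposition \ref{voronoi} give (\ref{invariance}).

Each class of $\mathfrak p^{-1}/\OO_F$ is Zariski dense in the real vector space $F_\infty$. So we can choose finitely many nonzero $\beta$, and weights $c_\beta$, such that in every class
\[
\sum c_\beta Q(\beta)=Q(0)/N\mathfrak p
\]
for all polynomials $Q$ on $F_\infty$ of degree less than $N$. In particular the sum of all the $c_\beta$ is one.

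Consider $\sum c_\beta\psi(\varkappa\beta d^\vee)$ on the support of $\phi^\vee$. At finite places other than $v$ the character is trivial. At $v$ it depends only on the class of $\beta$, and its sum over the classes is zero. At infinity, Taylor's formula shows that the weighted sum in each class is $1/N\mathfrak p+O(|\varkappa d^\vee|^N)$, with similar bounds for derivatives. The main terms therefore cancel. By (\ref{trivial}),
\[
\sum c_\beta\Theta_q(\phi_\beta)\ll z^{O(1)-N/3}\Lambda^{O_N(1)},
\]
and (\ref{invariance}) finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{global}}

Lemmas \ref{spectral}, \ref{unfold} and \ref{decay} give
\[
I(Y)\ll z^{O(1)}\big(L^{-N}+z^{-N/3}\big)\Lambda^{O_N(1)}.
\]
The left side does not depend on $N$ or $\varepsilon'$. Taking $N$ large and then $\varepsilon'$ small, we find that $I(Y)=O(Y^{-A})$ for every $A$.

The function $H$ is the Mellin transform of a compactly supported function. Expanding the Dirichlet series therefore shows that $I(Y)=0$ for small $Y$. Hence the Mellin transform of $I$ is entire. It continues $H(t)\mathcal E(\sigma+2it)L^S(\sigma+2it)$ to all complex $t$. We can choose $\eta$ so that $H$ is nonzero at any given point. Thus $\mathcal E(s)L^S(s)$ is entire.

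Theorem \ref{main} supplies a nonzero $\mathcal E$, so $L^S(s)$ is meromorphic. Suppose that, for some $v\notin S$ and some $i$, the relation (\ref{cover}) fails at $s_0$ for all $j\neq i$ and $l$. Then the same theorem lets us take $\mathcal E(s_0)\neq0$, so $s_0$ is not a pole. This proves the last assertion.

Now let $s_0$ be a pole, and fix $\nu\notin S$. Since $\pi_\nu$ is unitary, the largest and smallest of the $|\alpha_{i,\nu}|$ are reciprocal. Applying (\ref{cover}) to a largest parameter gives $\Re(s_0)\geq1$. Applying it to a smallest gives $\Re(s_0)\leq1$.

Finally, (\ref{cover}) confines the poles to finitely many cosets of $2\pi i\,\mathbb{Z}/\log N\nu$. Two such cosets, for places of different residue characteristics, have at most one point in common. So there are only finitely many poles.\qed

\end{document}
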